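# Global existence and asymptotics for quasi-linear one-dimensional Klein–Gordon equations with variable coefficients, and nonlinear geostrophic adjustment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ solve $u_{tt}+u=c^{-1}\partial_x[c\,(u_x+N(x,u_x))]$, where $N$ vanishes to second order in $u_x$, and where $c$ and $N$ converge rapidly as $x\to\pm\infty$ without being close to constants. We prove that small, smooth, decaying data give global solutions which decay like $t^{-1/2}$, and we compute the first term of their asymptotic expansion. The proof combines one Klainerman vector field and a semiclassical reduction to an ODE with a local decay estimate for $u_x$. As a consequence, geostrophic jets of any amplitude are asymptotically stable for the one-dimensional rotating shallow water system.

## Introduction

This paper is devoted to the long time behaviour of the rotating shallow water system
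$$
h_t+(hU)_X=0,\qquad U_t+UU_X+h_X=V,\qquad V_t+UV_X=-U. \tag{1}
$$
Here $h>0$ is the depth and $(U,V)$ is the velocity. Every positive function $\bar h(X)$ gives a steady solution $(\bar h,0,\bar h')$, called a geostrophic jet. According to Rossby's adjustment scenario [15], an unbalanced flow should radiate waves and settle down to a jet. Since (1) is hyperbolic, quasi-linear and undamped, a shock could form first. We show that the scenario is correct for small, smooth, localized perturbations of any jet with $\inf\bar h>0$ and $\bar h'\in\mathcal S(\mathbb R)$. The depths at $\pm\infty$ may differ.

In Lagrangian variables, the displacement of a particle from its final position solves
$$
u_{tt}+u=c(x)^{-1}\partial_x\big[c(x)\,(u_x+N(x,u_x))\big]. \tag{2}
$$
This is a quadratic quasi-linear Klein–Gordon equation. Its coefficients are constant only when the potential vorticity $(1+V_X)/h$ is constant.

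Let us review what is known. Zeitlin, Medvedev and Plougonven [19] used the Lagrangian formulation to study the adjusted state, and treated the relaxation by perturbative expansions. Cheng, Qu and Xie [2] exhibited data for (1) that form singularities. They also proved global existence for small data with *constant* potential vorticity. To our knowledge, the case of non-constant potential vorticity has remained open, even near the state of rest.

For constant coefficients, the small data theory begins with the vector fields of Klainerman [11] and the normal forms of Shatah [16]. In dimension one, Delort [3] proved global existence under a null condition for compactly supported data. Stingo [18] removed the support assumption for cubic nonlinearities, using the semiclassical method of [4]. Guo, Han and Zhang [6] treated the isentropic Euler–Poisson system. Lifespan bounds for general quasi-linear flows are given by Huang, Ifrim and Tataru [8].

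The global results with variable coefficients that we know of concern semi-linear equations. See Lindblad–Soffer [13], Sterbenz [17], Lindblad–Lührmann–Soffer [12], Germain–Pusateri [5] and Lührmann–Schlag [14]. These works show that a threshold resonance is a serious obstacle in the presence of quadratic terms. The linear part of (2) always has such a resonance, namely the constant function.

Our starting point is the idea of [18]. One works on the slices $t=\text{const}$, with the single field $Z=t\partial_x+x\partial_t$, and lets the energy of $Zu$ grow slowly. This confines the solution to a $t^{-1/2}$ neighbourhood of the manifold $\Lambda=\{x/t+\xi/\langle\xi\rangle=0\}$. There the equation reduces to an ODE, which gives the sharp uniform bound. Compact support is not needed. This matters here, because the data differ from the final jet by non-compact tails. We implement the reduction with wave packets, as in Ifrim–Tataru [10].

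The new difficulty is that $Z$ does not commute with (2). The commutator contains $t\,(c'/c)'u_x$, while $u$ decays locally only like $t^{-1/2}$. However, $\partial_x$ annihilates the resonance, and we prove that $tu_x$ is locally almost square integrable in time. That proof loses derivatives, which a quasi-linear problem cannot afford. We recover them from an energy whose two characteristic components carry monotone weights, in the spirit of Alinhac's ghost weight [1]. Quadratic terms are removed at the level of this energy, as in the modified energy method of [9].

The ODE also yields the asymptotics. The radiated waves show modified scattering, with an explicit logarithmic phase.

## 1. Statement of the main results

We assume that $c$ is smooth, $\inf c>0$ and $c'\in\mathcal S$, and we put $b=c'/c$. The real function $N(x,q)$ is smooth and bounded with all its derivatives on $\mathbb R\times[-q_0,q_0]$. Its partial derivative $N_x$, and all derivatives of $N_x$, decay rapidly in $x$, uniformly in $q$. Finally,
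$$N(x,q)=\kappa(x)q^2+\lambda(x)q^3+O(q^4).$$
With $q=u_x$ and $N=N(x,q)$, the Cauchy problem for (2) is
$$
(\Box+1)u=bq+\partial_xN+bN,\qquad (u,u_t)|_{t=1}=(u_0,u_1). \tag{1.1}
$$
Let $\kappa_\pm,\lambda_\pm$ be the limits of $\kappa,\lambda$ at $\pm\infty$, and set
$$
\Phi(\xi)=\xi^4\Big(\tfrac38\lambda_\pm+\tfrac13\kappa_\pm^2\xi^2\Big)\qquad\text{for }\pm\xi\le0 .
$$
For $|x|<t$ we write $\tau=\sqrt{t^2-x^2}$ and $\xi_0=-x/\tau$.

**Theorem 1.1 (Main Theorem).** *There are an integer $k$ and constants $\varepsilon_*,C>0$ with the following property. If $u_0,u_1\in\mathcal S$ are real and*
$$\varepsilon_0:=\|\langle x\rangle^2u_0\|_{H^{2k+1}}+\|\langle x\rangle^2u_1\|_{H^{2k}}\le\varepsilon_*,$$
*then (1.1) has a unique global smooth solution, and*
$$\sum_{|\alpha|\le k}\|\partial_{t,x}^\alpha u(t)\|_{L^\infty}\le C\varepsilon_0t^{-1/2}.$$
*There is a continuous function $W$, with $|W(\xi)|\le C\varepsilon_0\langle\xi\rangle^{-k}$, such that uniformly in $x$*
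$$
u=\mathbf 1_{|x|<t}\,\frac{\langle\xi_0\rangle^{1/2}}{\sqrt t}\,\operatorname{Im}\Big[W(\xi_0)\,e^{i\left(\tau+\frac\pi4+\Phi(\xi_0)|W(\xi_0)|^2\log t\right)}\Big]+O(\varepsilon_0t^{-2/3}). \tag{1.2}
$$
*Moreover $\|W\|_{L^2}$ is comparable to $\|u_0\|_{H^1}+\|u_1\|_{L^2}$. The constants depend only on $q_0$, $\inf c$ and finitely many of the bounds assumed on $c$ and $N$.*

In particular, the rate $t^{-1/2}$ is sharp for all nonzero data.

**Theorem 1.2 (Geostrophic adjustment).** *Let $\inf h_*>0$ and $h_*'\in\mathcal S$, and let $h_\pm$ be the limits of $h_*$ at $\pm\infty$. There are $m\in\mathbb N$ and $\varepsilon_*,C>0$ with the following property. Suppose that the data for (1) at $t=1$ differ from $(h_*,0,h_*')$ by a Schwartz function $d$, with $\varepsilon_0:=\|\langle X\rangle^md\|_{H^m}\le\varepsilon_*$. Then the solution is global and smooth. There is a jet $\bar h$, with $\|\bar h-h_*\|_{W^{1,\infty}}\le C\varepsilon_0$, such that*
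$$\|(h-\bar h,\;U,\;V-\bar h')(t)\|_{W^{1,\infty}}\le C\varepsilon_0t^{-1/2}.$$
*In the travel time coordinate of this jet, the particle displacement satisfies (1.2) with $\Phi(\xi)=3\xi^4\langle\xi\rangle^2/(4h_\pm)$ for $\pm\xi\le0$.*

Only one-dimensional perturbations are considered.

We use the notation
$$\|v\|_j=\sum_{|\alpha|\le j}\|\partial^\alpha_{t,x}v\|_{L^2_x},\qquad |v|_j=\sum_{|\alpha|\le j}\|\partial_{t,x}^\alpha v\|_{L^\infty_x},\qquad E_j(v)=\|v\|_{H^{j+1}}+\|v_t\|_{H^j}.$$
We put $S_t=(1,t)\times\mathbb R$. Inside a norm over $S_t$ or $(1,t)$, the letter $t$ denotes the integration variable. The Fourier transform in $x$ is unitary, and $D=-i\partial_x$.

The integer $k$ is even and large, and $\delta=1/k$. The letter $\sigma$ denotes positive numbers bounded by an absolute constant times $1/k$. We take $k$ so large that all of them are below $1/20$.

**Theorem 1.3 (Bootstrap Theorem).** *There is $A>1$ such that the following holds for small $\varepsilon_0$, with $\varepsilon=A\varepsilon_0$. Suppose that $u\in C^\infty([1,T];\mathcal S)$ solves (1.1) and that, on $[1,T]$,*
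$$\|u\|_{2k+1}+\big\|\,\|\langle x\rangle^{-1}u\|_{2k+1}\big\|_{L^2(1,t)}\le\varepsilon t^\delta, \tag{1.3a}$$
$$\|Zu\|_{k+1}+\big\|\,\|\langle x\rangle^{-2}Zu\|_{k+1}\big\|_{L^2(1,t)}\le\varepsilon t^\delta, \tag{1.3b}$$
$$|u|_{k+10}\le\varepsilon t^{-1/2}. \tag{1.3c}$$
*Then these bounds hold with $\varepsilon/2$ in place of $\varepsilon$.*

From now on we assume (1.3). Implicit constants do not depend on $A,\varepsilon_0,T$. We take $\varepsilon_0$ so small that $\varepsilon^{3/2}\le\varepsilon_0$, and we set
$$\varepsilon_1=\varepsilon_0^{2\delta}\varepsilon^{1-2\delta}=A^{-2\delta}\varepsilon .$$
It suffices to prove (1.3) with $C\varepsilon_1$ in place of $\varepsilon$. Sections 2 and 3 do this for (1.3a) and (1.3b). Sections 4 and 5 treat (1.3c) and the asymptotics. Two linear lemmas are proved in the appendix.

## 2. Energy estimates

### 2.1. Consequences of the a priori bounds

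Put $g=N_q(x,q)$, $s=\sqrt{1+g}$ and $\mathcal P=\partial_t^2+1-\partial_xs^2\partial_x$. Since $[Z,\Box]=0$ and $[Z,\partial_x]=-\partial_t$, we have
$$r:=(\Box+1)q=\partial_x^2N+\partial_x\big(b(q+N)\big), \tag{2.1}$$
$$\mathcal PZu=b\,\partial_xZu+tb'q-bu_t-\partial_x(gu_t)-gq_t+t\,\partial_xN_x+Z(bN), \tag{2.2}$$
$$tq=Zu-xu_t. \tag{2.3}$$
Together with (1.1), these identities allow us to trade two time derivatives for space derivatives in all the norms below. We therefore estimate only expressions with at most one time derivative.

The local size of $q$ is measured by
$$\mu(t)=\|\langle x\rangle^{-2}q\|_{k+40},\qquad \mu_1=\mu+\varepsilon^2/t .$$

**Lemma 2.1.** *We have*
$$E_0(u)\lesssim\varepsilon_0,\qquad E_0(\langle x\rangle^2u)\lesssim\varepsilon_0t^2, \tag{2.4}$$
$$\|t\langle x\rangle^{-1}q\|_{k+1}+t^{-1}\|\langle x\rangle u\|_k\lesssim\varepsilon t^\delta,\qquad |u|_{k+40}\lesssim\varepsilon t^{-1/2+\sigma}, \tag{2.5}$$
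$$\|\mu\|_{L^2((t,2t)\cap(1,T))}\lesssim\varepsilon t^{-1+\sigma},\qquad \int_t^T\mu\lesssim\varepsilon t^{-1/2+\sigma}. \tag{2.6}$$
*The bounds (2.6) use only (1.3a) and (1.3b), and improve with them.*

*Proof.* The density $e=c\big(\frac12(u_t^2+u^2+q^2)+\int_0^qN\big)$ satisfies $\partial_te=\partial_x[cu_t(q+N)]$, and the flux is $O(e)$. So $\int e$ is conserved, and
$$\frac d{dt}\int\langle x\rangle^4e\lesssim\Big(\int\langle x\rangle^4e\Big)^{3/4}\Big(\int e\Big)^{1/4}.$$
This gives (2.4).

The three bounds in (2.5) follow respectively from (2.3), from interpolation between (2.4) and (1.3a), and from interpolation between (1.3c) and (1.3a).

On $(t,2t)$, the $L^2$ norm of $\|\langle x\rangle^{-2}q\|_{k+1}$ is $O(\varepsilon t^{-1+\delta})$, by (2.3). That of $\|\langle x\rangle^{-2}q\|_{2k}$ is $O(\varepsilon t^\delta)$. Interpolation and the Cauchy–Schwarz inequality give (2.6). ∎

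### 2.2. Integration of cubic terms

Let $\mathcal K$ be the bilinear multiplier with symbol $1/\Delta$, where $\Delta=3+4(\xi_1^2+\xi_1\xi_2+\xi_2^2)$. Thus
$$\mathcal K(f_1,f_2)(x)=\int_{\mathbb R^2}K(y)f_1(x-y_1)f_2(x-y_2)\,dy .$$
Up to a linear change of variables, $K$ is a Bessel kernel. Hence $K$ and $\nabla K$ are integrable against every polynomial weight. Comparing symbols, we also have
$$4\mathcal K(f_1,f_2'')=-f_1f_2+3\mathcal K(f_1,f_2)-4\mathcal K(f_1'',f_2)-4\mathcal K(f_1',f_2').$$
These facts and the Leibniz rule give
$$\|\mathcal K(f_1,f_2)\|_{H^{j+2}}\lesssim\|f_1\|_{W^{2,\infty}}\|f_2\|_{H^j},\qquad j=-2,-1,0. \tag{2.7}$$

For functions of $(t,x)$, put $r_i=(\Box+1)f_i$ and
$$\mathcal T(f_1,f_2)=\mathcal K(f_1,f_2)+2\mathcal K(\partial_xf_1,\partial_xf_2)+2\mathcal K(\partial_tf_1,\partial_tf_2),$$
$$\dot{\mathcal T}=\partial_t\mathcal T-2\mathcal K(r_1,\partial_tf_2)-2\mathcal K(\partial_tf_1,r_2).$$
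So $\dot{\mathcal T}$ is $\partial_t\mathcal T$ with $\partial_t^2f_i$ replaced by $-\langle D\rangle^2f_i$. The identity $4\langle\xi_1\rangle^2\langle\xi_2\rangle^2-(1-2\xi_1\xi_2)^2=\Delta$ gives Shatah's normal form in the form
$$\partial_t\dot{\mathcal T}+\langle D\rangle^2\mathcal T=f_1f_2+\mathcal R(f_1,r_2)+\mathcal R(f_2,r_1), \tag{2.8}$$
where $\mathcal R(f,r)=\mathcal K(f,r)+2\mathcal K(f_x,r_x)-2\mathcal K(\langle D\rangle^2f,r)$.

For a function $\eta$, set $\eta^\pm=\eta_t\pm s\eta_x$. Then
$$(\partial_t\mp s\partial_x)\eta^\pm=-\eta+\mathcal P\eta+(ss_x\pm s_t)\eta_x. \tag{2.9}$$

**Lemma 2.2.** *Assume that*
$$|G|_5\lesssim\varepsilon t^{-1/2},\qquad |(\Box+1)G|_5\lesssim\mu_1, \tag{2.10}$$
$$E_0(\eta_i)+\|\mathcal P\eta_i\|_{L^2(S_t)}\lesssim\varepsilon t^\delta,\qquad i=1,2. \tag{2.11}$$
*If $A_i$ is one of $\eta_i,\partial_t\eta_i,\partial_x\eta_i,\eta_i^\pm$, then $\big|\int_{S_t}GA_1A_2\big|\lesssim\varepsilon^3t^{2\delta}$.*

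*Proof.* Write $\equiv$ for equality modulo terms whose integral over $S_t$ is $O(\varepsilon^3t^{2\delta})$. By (2.6) and dyadic summation in time, this covers terms whose $x$-integral is bounded by
$$\mu_1\varepsilon^2t^{2\delta}+\varepsilon^2t^{-1/2+\delta}\|\mathcal P\eta_i\|_{L^2}. \tag{2.12}$$
Since $s-1=O(\varepsilon t^{-1/2})$, we may pass freely between $(\partial_t\eta,\partial_x\eta)$ and $(\eta^+,\eta^-)$.

Let $\partial_+=\partial_t+\partial_x$. We have $G=-(\partial_t-s\partial_x)\partial_+G+O(\mu_1)$. Integration by parts and (2.9) give
$$G\eta_1^+\eta_2^+\equiv-(\partial_+G)(\eta_1\eta_2^++\eta_1^+\eta_2).$$
The term $G\eta_1^-\eta_2^-$ is symmetric. Integrating by parts in $\eta_1^+=(\partial_t+s\partial_x)\eta_1$, we also get
$$G\eta_1^+\eta_2^-\equiv-(\partial_+G)\eta_1\eta_2^-+G\eta_1\eta_2 .$$
It remains to treat $G\eta_1\phi$, with $\phi\in\{\eta_2,\partial_x\eta_2,\partial_t\eta_2\}$, using only four derivatives in (2.10).

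Let $\dot\phi$ be $\partial_t\eta_2$, $\partial_x\partial_t\eta_2$ or $-\langle D\rangle^2\eta_2$, respectively. Then $(\phi,\dot\phi)$ is $O(\varepsilon t^\delta)$ in $L^2\times H^{-1}$. The pair $(\partial_t\phi-\dot\phi,\ \partial_t\dot\phi+\langle D\rangle^2\phi)$ is bounded in $H^{-1}\times H^{-2}$ by $\|(\Box+1)\eta_2\|_{H^{-1}}$. Note that
$$\|(\Box+1)\eta_i\|_{H^{-1}}\lesssim\|\mathcal P\eta_i\|_{L^2}+\varepsilon^2t^{-1/2+\delta}.$$
Take $\mathcal T=\mathcal T(G,\eta_1)$. By (2.7), $(\mathcal T,\dot{\mathcal T})$ is $O(\varepsilon^2t^{-1/2+\delta})$ in $H^2\times H^1$. By (2.7) and (2.8), the pair $(\partial_t\mathcal T-\dot{\mathcal T},\ \partial_t\dot{\mathcal T}+\langle D\rangle^2\mathcal T-G\eta_1)$ is bounded in $H^1\times L^2$ by
$$\mu_1\varepsilon t^\delta+\varepsilon t^{-1/2}\|(\Box+1)\eta_1\|_{H^{-1}}.$$
Therefore $\frac d{dt}\int(\dot{\mathcal T}\phi-\mathcal T\dot\phi)$ equals $\int G\eta_1\phi$, up to terms bounded by (2.12). Integrating in time concludes the proof. ∎

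By (2.1) and (1.3c), condition (2.10) holds for
$$G=a(x)\,\partial_{t,x}^\alpha q,\qquad|\alpha|\le k+1, \tag{2.13}$$
whenever $a$ is bounded and all its derivatives are $O(\langle x\rangle^{-2})$.

### 2.3. The weighted energy

Let $\mathcal E$ be the family of functions $\sqrt c\,\partial_x^ju$ $(j\le2k)$ and $\sqrt c\,\partial_x^jZu$ $(j\le k)$.

**Lemma 2.3.** *Every $\eta\in\mathcal E$ satisfies (2.11), and*
$$\mathcal P\eta=\ell+\sum G\,\partial\eta'+e,\qquad\|e\|_{L^2}\lesssim\mu_1\varepsilon t^\delta .$$
*Here the sum is finite, $\eta'\in\mathcal E$, $\partial\in\{\partial_t,\partial_x\}$, and $G$ has the form (2.13). With some $b_i,\tilde b_i\in\mathcal S$,*
$$\ell=\sum_{i\le j}b_i\partial_x^iu\ \ \text{ if }\eta=\sqrt c\,\partial_x^ju,\qquad \ell=\sum_{i\le j}(b_i\partial_x^iZu+\tilde b_i\partial_x^iu_t)\ \ \text{ if }\eta=\sqrt c\,\partial_x^jZu .$$

*Proof.* Apply $\sqrt c\,\partial_x^j$ to (1.1) and (2.2). As $2(\sqrt c)'=b\sqrt c$, the top order linear term containing $b$ cancels. After (2.3) is used in $tb'q$, the other linear terms form $\ell$. The top order nonlinear term is included in $\mathcal P\eta$. The remaining terms are of three kinds.

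- Some have a rapidly decaying coefficient and are at least quadratic. We put the weight on a factor $\partial^\alpha q$ with $|\alpha|\le k+1$, which is then $O(\mu)$ in $L^\infty$. Another factor is $O(\varepsilon t^\delta)$ in $L^2$. This remains true when there is an explicit factor $t$, by (2.5).
- Some are at least cubic. At most one factor is not controlled by (1.3c), so they are $O(\varepsilon^3t^{-1+\delta})$ in $L^2$.
- The others are quadratic, with coefficient a constant multiple of $\kappa\sqrt c$. Those from (1.1) are $\partial_x^iq\,\partial_x^{j+1-i}q$, in which one factor has at most $\max(k,1)$ derivatives. Those from (2.2) are products of some $\partial^\alpha q$, $|\alpha|\le k+1$, with $\partial_x\partial_x^iZu$ $(i\le j)$ or $\partial_t\partial_x^iu$ $(i\le j+1)$. Modulo the first kind, they have the form $G\,\partial\eta'$.

The bound (2.11) now follows from (1.3) and (2.6). ∎

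**Proposition 2.4 (Propagation of the energy bounds).** *The bound (1.3a) holds with $C\varepsilon_1$ in place of $\varepsilon$. So does (1.3b), provided that*
$$\|t\langle x\rangle^{-2}q\|_{L^2(S_t)}\lesssim\varepsilon_0t^\delta. \tag{2.14}$$

*Proof.* For $\nu\in\{1,2\}$, let $m_\pm=\exp\big(\pm\int_0^x\langle y\rangle^{-2\nu}dy\big)$. For $\eta\in\mathcal E$ set
$$\mathbf E=\sum_\pm\int m_\pm\big((\eta^\pm)^2+\eta^2\big)dx\ \simeq\ E_0(\eta)^2 .$$
By (2.9),
$$\frac{d\mathbf E}{dt}=\sum_\pm\int\Big[\mp(m_\pm s)_x\big((\eta^\pm)^2-\eta^2\big)+2m_\pm\eta^\pm\big(\mathcal P\eta+(ss_x\pm s_t)\eta_x\big)\Big]dx .$$
We have $\mp m_\pm'=-\langle x\rangle^{-2\nu}m_\pm$ and $\partial s=\kappa\,\partial q+O(\mu_1)$. Insert Lemma 2.3 and apply Lemma 2.2 to every cubic term. The Cauchy–Schwarz inequality for the term containing $\ell$ then gives
$$
E_0(\eta)^2+\|\langle x\rangle^{-\nu}\nabla_{t,x}\eta\|^2_{L^2(S_t)}\lesssim\varepsilon_0^2t^{2\delta}+\|\langle x\rangle^{-\nu}\eta\|^2_{L^2(S_t)}+\|\langle x\rangle^{\nu}\ell\|^2_{L^2(S_t)}. \tag{2.15}
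$$
The right side involves one derivative fewer than the left.

By (2.4) and (1.3c),
$$\|\langle x\rangle^{-1}u\|_{L^2}\lesssim\min(\varepsilon_0,\varepsilon t^{-1/2})\le\varepsilon_1t^{-1/2+\delta}.$$
So (2.15), with $\nu=1$ and $\eta=\sqrt c\,\partial_x^ju$, improves (1.3a) by induction on $j$.

Next, (2.3) and (2.14) give $\|\langle x\rangle^{-2}Zu\|_{L^2(S_t)}\lesssim\varepsilon_1t^\delta$. The same induction, with $\nu=2$ and $\eta=\sqrt c\,\partial_x^jZu$, improves (1.3b). ∎

## 3. Normal form and local decay

This section proves (2.14). Since that estimate involves no high derivatives, we may now lose some.

Put $\mathcal T=\mathcal T(q,q)$ and $w=u-\partial_x(\kappa\mathcal T)$. By (2.8),
$$(\Box+1)\mathcal T=q^2+\mathcal B(r),\qquad \mathcal B(r)=2\mathcal R(q,r)+4\partial_t\mathcal K(q_t,r).$$
Hence
$$(\Box+1)w=bw_x+\partial_xF_1+F_2, \tag{3.1}$$
where
$$F_1=N-\kappa q^2-\kappa\mathcal B(\partial_x^2N),$$
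$$F_2=bN+b\,\partial_x^2(\kappa\mathcal T)+\partial_x\big[2\kappa'\mathcal T_x+\kappa''\mathcal T-\kappa\mathcal B\big(\partial_x(b(q+N))\big)\big].$$

**Lemma 3.1.** *We have*
$$\|w-u\|_{2k-3}+\|Z(w-u)\|_{k-10}\lesssim\varepsilon^2t^{-1/2+\delta},\qquad|w-u|_{k+30}\lesssim\varepsilon^2t^{-1+\sigma}, \tag{3.2}$$
$$\|F_1\|_{k-10}+\|ZF_1\|_{k-10}\lesssim\varepsilon^3t^{-1+\delta}+\varepsilon^2\mu,\qquad\|xF_1\|_{k-10}\lesssim\varepsilon^3t^\delta, \tag{3.3}$$
$$\|\langle x\rangle^2F_2\|_{k+20}+\|\langle x\rangle^{-2}(w_x-q)\|_{k+20}\lesssim\varepsilon t^{-1/2+\sigma}\mu. \tag{3.4}$$

*Proof.* All these expressions are superpositions of products of translates of $\partial^\alpha q$, $|\alpha|\le4$, with bounded coefficients. The function $w-u$ is quadratic and $F_1$ is at least cubic. The function $F_2$ is at least quadratic, and each of its terms contains a rapidly decaying coefficient.

The decay of $K$ lets us move polynomial weights from one factor to another. It also gives a Leibniz rule for $Z$, since
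$$Z[f(t,x-y)]=(Zf+yf_t)(t,x-y).$$
When $Z$ falls on a coefficient, it produces $t$ times a rapidly decaying function. This is estimated by (2.5) in (3.2), and by $\mu$ in (3.3).

For the $L^2$ bounds, we put the factor carrying $Z$, the weight or the most derivatives in $L^2$, and the others in $L^\infty$. The claims then follow from (1.3) and (2.5). ∎

For a function $v$, let $z_v=v_t+i\langle D\rangle v$ and $f_v=e^{-it\langle D\rangle}z_v$. Since $(\partial_t-i\langle D\rangle)z_v=(\Box+1)v$, we have
$$Zz_v=i\,e^{it\langle D\rangle}x\langle D\rangle f_v+x(\Box+1)v .$$
The commutator $[x,\langle D\rangle]$ is bounded, so
$$\|\langle x\rangle f_v\|_{H^j}\lesssim E_j(Zv)+E_j(v)+\|x(\Box+1)v\|_{H^j}. \tag{3.5}$$

The next lemma is proved in the appendix. It is where the vanishing of $\partial_x$ on the resonance is used.

**Lemma 3.2.** *Let $\frac12<\beta<1$. If $(\Box+1-b\partial_x)v=F$, and $v$ and $F$ vanish for $t\le1$, then*
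$$\|t^\beta\langle x\rangle^{-2}v_x\|_{L^2(S_t)}\lesssim\|t^\beta\langle x\rangle^2F\|_{L^2(S_t)}.$$

**Proposition 3.3 (Local decay).** *The estimate (2.14) holds.*

*Proof.* For $t\le2$ it follows from (2.4). Let $\vartheta(t)$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Solve the constant coefficient equation $(\Box+1)\Theta=\vartheta F_1$ with zero data at $t=1$.

By (3.3) and (2.6), the functions $\vartheta F_1$ and $Z(\vartheta F_1)$ are $O(\varepsilon^3t^\delta)$ in $L^1((1,t);H^3)$. The free energy inequality and (3.5) give $\|\langle x\rangle f_\Theta\|_{H^3}\lesssim\varepsilon^3t^\delta$. The dispersive estimate $\|e^{it\langle D\rangle}f\|_{L^\infty}\lesssim t^{-1/2}\|\langle D\rangle^2f\|_{L^1}$ (see [7, §7.2]) then yields
$$\|\Theta_t\|_{W^{1,\infty}}\lesssim\varepsilon^3t^{-1/2+\delta}.$$

We also use the classical Kato smoothing estimate
$$\sup_x\|\partial_x\langle D\rangle^{-1}e^{\pm it\langle D\rangle}f\|_{L^2_t}\lesssim\|f\|_{L^2}.$$
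It follows from the change of variable $\xi\mapsto\langle\xi\rangle$ on each half-line and Plancherel's theorem in $t$. By Duhamel's formula,
$$\sup_x\|\partial_xZ\Theta\|_{L^2(1,t)}\lesssim\varepsilon^3t^\delta .$$
Since $t\Theta_{xx}=\partial_xZ\Theta-\Theta_t-x\Theta_{tx}$, we obtain
$$\|t\langle x\rangle^{-2}\Theta_{xx}\|_{L^2(S_t)}\lesssim\varepsilon^3t^\delta. \tag{3.6}$$

The function $v=\vartheta w-\Theta_x$ solves
$$(\Box+1-b\partial_x)v=F:=b\Theta_{xx}+\vartheta F_2+2\vartheta'w_t+\vartheta''w .$$
On $[1,2]$ we have $\|\langle x\rangle^2(w,w_t)\|_{L^2}\lesssim\varepsilon_0$. This follows from (2.4) for $u$, and from (2.5) for $w-u$, with one weight on each factor. With (3.6), (3.4) and (2.6), we get
$$\|t\langle x\rangle^2F\|_{L^2(S_t)}\lesssim\varepsilon_0t^\delta.$$
Take $\beta=1-\delta/2$. Dyadic summation gives $\|t^\beta\langle x\rangle^2F\|_{L^2(S_t)}\lesssim\varepsilon_0t^{\delta/2}$. By Lemma 3.2,
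$$\|t\langle x\rangle^{-2}v_x\|_{L^2(S_t)}\lesssim\varepsilon_0t^\delta.$$
For $t\ge2$ we have $q=v_x+\Theta_{xx}+(q-w_x)$. The last two terms are controlled by (3.6) and (3.4). ∎

Thus (1.3a), (1.3b) and (2.6) all hold with $C\varepsilon_1$ in place of $\varepsilon$.

## 4. Semiclassical reduction to an ODE

### 4.1. Localization on $\Lambda$

Let $z=z_w$ and $f=f_w$. From (3.5), Lemma 3.1 and the improved energy bounds,
$$\|f\|_{H^{2k-4}}+\|\langle x\rangle f\|_{H^{k-11}}\lesssim\varepsilon_1t^\delta .$$
Put $R=t^{2/k}$, so that every fixed power of $R$ is $t^\sigma$. The function $\hat g=\langle\xi\rangle^{k+45}\hat f$ satisfies
$$\|\hat g\|_{H^1(|\xi|\le8R)}\lesssim\varepsilon_1t^\sigma,\qquad \|\hat g\|_{L^\infty(|\xi|\ge R)}\lesssim\varepsilon_1t^{-1/2},\qquad\|\hat g\|_{L^1(|\xi|\ge R)}\lesssim\varepsilon_1t^{-1}. \tag{4.1}$$
Indeed, on $|\xi|\ge R$ the inequality $\|F\|_{L^\infty}^2\le2\|F\|_{L^2}\|F'\|_{L^2}$ gives $|\hat g|^2\lesssim\varepsilon_1^2t^{2\delta}R^{105-k}$. The $L^1$ bound follows from Cauchy–Schwarz.

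The next lemma is also proved in the appendix.

**Lemma 4.1.** *If $|m|+|m'|\le\langle\xi\rangle^{k+40}$, then, uniformly in $x$,*
$$m(D)z=\mathbf 1_{|x|<t}\,t^{-1/2}e^{i(\tau+\pi/4)}\langle\xi_0\rangle^{3/2}m(\xi_0)\hat f(t,\xi_0)+O(\varepsilon_1t^{-3/4+\sigma}).$$

Let $p=k+12$, which is even, and $a(t,\xi)=\langle\xi\rangle^p\hat f(t,\xi)$. Fix a real $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi=1$. We average $a$ at the scale $t^{-1/2}$:
$$\gamma(t,\xi)=\int\varphi(\theta)\,a(t,\xi+\theta/\sqrt t)\,d\theta .$$
By (4.1),
$$|\gamma-a|\lesssim\varepsilon_1t^{-1/4+\sigma}\qquad\text{for }|\xi|\le R. \tag{4.2}$$

### 4.2. Development of the nonlinearity on $\Lambda$

**Proposition 4.2 (Reduction to an ODE).** *There is a constant $t_0$ such that, for $t\ge t_0$ and $|\xi|\le R$,*
$$\partial_t\gamma=\frac it\,\Phi(\xi)|\hat f(t,\xi)|^2\gamma+O(\varepsilon_1t^{-5/4+\sigma}+\mu). \tag{4.3}$$

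*Proof.* Write $\omega=\langle\xi\rangle$ and $x_\xi=-t\xi/\omega$. We have $\gamma=\int\langle D\rangle^pz\;\bar{\mathbf v}\,dx$, where
$$\mathbf v=\frac1{\sqrt{2\pi}}\int\varphi(\theta)e^{i(x\xi'+t\langle\xi'\rangle)}d\theta=e^{i(x\xi+t\omega)}\,\Psi\Big(\frac{x-x_\xi}{\sqrt t}\Big),\qquad\xi'=\xi+\frac\theta{\sqrt t}.$$
By Taylor's formula for $\langle\xi'\rangle$, the functions $\Psi$ remain in a bounded subset of $\mathcal S$. By (3.1),
$$\partial_t\gamma=\frac1{2t}\int(\theta\varphi)'\,a(t,\xi')\,d\theta+\int\langle D\rangle^p(bw_x+F_2+\partial_xF_1)\,\bar{\mathbf v}\,dx .$$
The first term is $O(\varepsilon_1t^{-5/4+\sigma})$, by (4.1) and because $(\theta\varphi)'$ has mean zero. The terms $bw_x$ and $F_2$ contribute $O(\mu)$, by (3.4).

In the last term we may restrict the integral to $I=\{|x-x_\xi|\le R\sqrt t\}$. For large $t$ we have $I\subset(-t,t)$, and $|\xi_0-\xi|\lesssim t^{-1/2+\sigma}$ on $I$. Put
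$$Y(x)=t^{-1/2}e^{i(\tau+\pi/4)}\omega^{3/2}\hat f(t,\xi).$$
Lemma 4.1 and (4.1) show that, on $I$,
$$m(D)z=m(\xi)Y+O(\varepsilon_1t^{-3/4+\sigma}). \tag{4.4}$$

On $\pm x>0$, we replace $F_1$ by
$$F_1^\pm=\lambda_\pm q^3-\kappa_\pm^2\,\mathcal B(\partial_x^2q^2),$$
and in this expression we replace $q_{tt}$ by $-\langle D\rangle^2q$. By (2.1) and (2.5), the resulting error in $\langle D\rangle^p\partial_xF_1$ is
$$O\big(\varepsilon^4t^{-2+\sigma}+\varepsilon^3\langle x\rangle^{-2}t^{-3/2+\sigma}\big).$$
It is acceptable, since $|\mathbf v|\lesssim1$ and $\|\mathbf v\|_{L^1}\lesssim\sqrt t$.

What remains is a superposition of products of three translates of $\partial_x^jq$ and $\partial_x^jq_t$, with $j\le k+20$. By (3.2), we may replace $q$ by $w_x=\operatorname{Im}\partial_x\langle D\rangle^{-1}z$, and $q_t$ by $\operatorname{Re}\partial_xz$. Now apply (4.4) to each factor. A translation by $y$ is a multiplier and costs a factor $\langle y\rangle$, which is absorbed by $K$.

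Up to $O(\varepsilon^3t^{-7/4+\sigma})$, the value at $x\in I$ is therefore obtained by evaluating $\langle D\rangle^p\partial_xF_1^\pm$, at $t'=x'=0$, on the free plane wave
$$Q+\bar Q,\qquad Q=\frac\xi{2\omega}\,Y(x)\,e^{i(\omega t'+\xi x')}.$$
If $|\xi|\le t^{-1/4}$, the factor $\xi^3$ makes this value acceptable as an error. The same holds for the first term on the right of (4.3). So assume $|\xi|\ge t^{-1/4}$. Then $I$ lies in the half-line $\pm x>0$ for which $\pm\xi<0$.

On the plane wave, $\partial_x^2q^2=-4\xi^2(Q^2+\bar Q^2)$. The symbol of $\mathcal B$ on the pair $(\bar Q,Q^2)$ is
$$\frac{2+8\xi^2}{3+12\xi^2}=\frac23 .$$
Thus the first harmonic of $F_1^\pm$ is $(3\lambda_\pm+\frac83\kappa_\pm^2\xi^2)|Q|^2Q$. On $I$, we obtain
$$\langle D\rangle^p\partial_xF_1^\pm=\frac it\Phi(\xi)|\hat f|^2\,\omega^pY+t^{-3/2}\sum_{j\in\{-3,-1,3\}}d_je^{ij\tau}+O(\varepsilon^3t^{-7/4+\sigma}).$$
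Here the $d_j=O(\varepsilon^3t^\sigma)$ do not depend on $x$.

By (4.4), we may replace $\omega^pY$ by $\langle D\rangle^pz$. Integration against $\bar{\mathbf v}$ then gives the main term of (4.3).

For the other harmonics, $\partial_x\tau=\xi_0$ gives
$$\partial_x(j\tau-x\xi)=(j-1)\xi+O(t^{-1/2+\sigma})\qquad\text{on }I.$$
One integration by parts shows that $|\xi|\,\big|\int_Ie^{ij\tau}\bar{\mathbf v}\,dx\big|\lesssim t^\sigma$. Their contribution is therefore $O(\varepsilon^3t^{-5/4+\sigma})$. ∎

## 5. Study of the ODE and conclusion

### 5.1. The uniform bound

**Proposition 5.1 (Propagation of the uniform bound).** *We have $|a|\lesssim\varepsilon_1$ and $|u|_{k+10}\lesssim\varepsilon_1t^{-1/2}$.*

*Proof.* Let $t_\xi=\max(t_0,|\xi|^{k/2})$. For $t\le t_\xi$, the bound on $a$ follows from (4.1).

For $t\ge t_\xi$ we use (4.3). Since $\Phi$ is real, the main term does not change $|\gamma|$. By the improved form of (2.6), the integral of the remainder over $(t,T)$ is $O(\varepsilon_1t^{-1/4+\sigma})$. With (4.2), this gives $|a|\lesssim\varepsilon_1$.

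Now $w=\operatorname{Im}\langle D\rangle^{-1}z$ and $w_t=\operatorname{Re}z$. Lemma 4.1 and (3.2) give the bound on $u$. ∎

Propositions 2.4, 3.3 and 5.1 give (1.3) with $CA^{-2\delta}\varepsilon$ in place of $\varepsilon$. Taking $A$ large proves Theorem 1.3.

### 5.2. Asymptotics

Suppose that $T=\infty$. By (4.2), we may replace $|\hat f|^2$ by $\omega^{-2p}|\gamma|^2$ in (4.3). The remainder still has integral $O(\varepsilon t^{-1/4+\sigma})$ over $(t,\infty)$.

So $\omega^{-p}|\gamma|$ converges at that rate to a limit $w_\infty(\xi)$. It follows that $\gamma\,e^{-i\Phi w_\infty^2\log t}$ converges at the same rate. Call its limit $\omega^pW(\xi)$, so that $|W|=w_\infty$. We obtain
$$\langle\xi\rangle^p\,\big|\hat f(t,\xi)-W(\xi)e^{i\Phi(\xi)|W(\xi)|^2\log t}\big|\lesssim\varepsilon t^{-1/4+\sigma} \tag{5.1}$$
for $t\ge t_\xi$.

This also holds for $t\le t_\xi$. Indeed, (4.1) and (5.1) at time $t_\xi$ bound both terms separately. Since (5.1) is uniform in $\xi$, the function $W$ is continuous.

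### 5.3. End of the proofs

*Proof of Theorem 1.1.* We use the classical local theory [7, Ch. 6]. For Schwartz data with $q$ small, (1.1) has a unique local solution, smooth in time with values in $\mathcal S$. It continues as long as $q$ stays small and $E_{2k}(u)$ stays bounded.

For large $A$, the bounds (1.3) hold strictly at $t=1$. Theorem 1.3 and a continuity argument give a global solution satisfying (1.3). Formula (1.2) follows from (3.2), from Lemma 4.1 with $m=\langle\xi\rangle^{-1}$, and from (5.1).

Finally, (5.1) gives $\|z(t)\|_{L^2}\to\|W\|_{L^2}$. By (3.2) and conservation of energy, this limit is comparable to $\|u_0\|_{H^1}+\|u_1\|_{L^2}$. ∎

*Proof of Theorem 1.2.* Let $(h_0,U_0,V_0)$ be the data. Label the particles by their mass coordinate $y=\int_0^{X_0}h_0$, and let $X(t,y)$ be their position. Then $h=1/X_y$, $U=X_t$, and $V+X=M(y)$ does not depend on time. For smooth solutions with $X_y>0$, system (1) is equivalent to
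$$X_{tt}+X+\partial_yP(X_y)=M(y),\qquad P(J)=\tfrac12J^{-2}. \tag{5.2}$$

We first construct a steady solution $\bar X=X_0-u_0$. With $J_0=X_0'$, its equation is
$$u_0+\partial_y\big[P(J_0)-P(J_0-u_0')\big]=(h_0'-V_0)(X_0).$$
The right side is a Schwartz function, of size $O(\varepsilon_0)$ in $\langle y\rangle^{-m}H^{m-1}$.

The linear part is $1-\partial_yJ_0^{-3}\partial_y$. It is coercive, and weighted energy estimates show that it is an isomorphism from $\langle y\rangle^{-m}H^{m+1}$ to $\langle y\rangle^{-m}H^{m-1}$, with uniform bounds. The contraction principle gives a solution $u_0=O(\varepsilon_0)$. Elliptic regularity and the same weighted estimates show that $u_0\in\mathcal S$.

Put $\bar J=\bar X'$ and $\bar h(\bar X)=1/\bar J$. The steady equation says that $M-\bar X=\bar h'(\bar X)$. So $\bar X$ is a geostrophic jet, $O(\varepsilon_0)$-close to $h_*$ and with the same limits $h_\pm$.

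Now set $u=X-\bar X$, $c=\bar h^{3/2}$ and $dx=dy/c$. Then (5.2) becomes (2), with data $(u_0,U_0(X_0))$ and
$$N=\frac{\sqrt{\bar h}}2\Big(1-\big(1+q/\sqrt{\bar h}\big)^{-2}\Big)-q=-\frac{3}{2\sqrt{\bar h}}\,q^2+\frac2{\bar h}\,q^3+O(q^4).$$
For $m$ large, the finitely many bounds on which Theorem 1.1 depends hold uniformly, and the data are $O(\varepsilon_0)$ in its norm. So $u$ is global, and the values of $\kappa_\pm,\lambda_\pm$ give the stated $\Phi$.

The map $X=\bar X+u$ remains a diffeomorphism, and
$$h=(\bar J+u_y)^{-1},\qquad U=u_t,\qquad V=\bar h'(\bar X)-u .$$
The Eulerian estimate follows from the decay of $u$. ∎

## Appendix

*Proof of Lemma 3.2.* By causality, we may assume that $F$ vanishes after time $t$, and prove the estimate on $(1,\infty)$.

The operator $L=-c^{-1}\partial_xc\,\partial_x$ is self-adjoint and nonnegative on $L^2(c\,dx)$. For $\operatorname{Im}\zeta\ge0$, consider the system
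$$\psi'=\zeta\phi,\qquad\phi'=-\zeta\psi-b\phi,$$
which implies $L\psi=\zeta^2\psi$. It has solutions $(\psi_\pm,\phi_\pm)=e^{\pm i\zeta x}\mathbf m_\pm$, with $\mathbf m_\pm\to(1,\pm i)$ as $x\to\pm\infty$. For instance,
$$\mathbf m_+(x)=\binom1i+\int_x^\infty e^{(x-y)\zeta(\mathsf J-i)}\begin{pmatrix}0&0\\0&b(y)\end{pmatrix}\mathbf m_+(y)\,dy,\qquad\mathsf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
The exponential is a normal matrix with eigenvalues $1$ and $e^{2i\zeta(y-x)}$. Gronwall's inequality gives $|\mathbf m_\pm|\lesssim1$ and $|\partial_\zeta\mathbf m_\pm|\lesssim\langle x\rangle$, uniformly in $\zeta$.

The quantity $\mathcal W=c(\phi_+\psi_--\psi_+\phi_-)$ does not depend on $x$. The fluxes $j_\pm=c\operatorname{Im}(\bar\psi_\pm\phi_\pm)$ satisfy
$$j_\pm'=-c\operatorname{Im}\zeta\,(|\psi_\pm|^2+|\phi_\pm|^2).$$
Hence $e^{\pm2x\operatorname{Im}\zeta}j_\pm$ is nonincreasing, and $\pm j_\pm(0)\ge c_\pm:=c(\pm\infty)$. Taking the imaginary part of $\mathcal W/(\psi_+\psi_-)$ at $x=0$, we find
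$$\frac{|\mathcal W|}{|\psi_+\psi_-|}\ge\frac{c_+}{|\psi_+|^2}+\frac{c_-}{|\psi_-|^2},\qquad\text{so that}\qquad|\mathcal W|\ge2\sqrt{c_+c_-}.$$

The kernel of $(L-\zeta^2)^{-1}$ is
$$-(\zeta\mathcal W)^{-1}\psi_+(\max(x,y))\,\psi_-(\min(x,y))\,c(y).$$
Differentiation in $x$ cancels the factor $\zeta^{-1}$. The kernel of $\partial_x(L-\zeta^2)^{-1}$ is thus bounded, and its $\zeta$-derivative is $O(\langle x\rangle+\langle y\rangle)$. Therefore
$$\mathcal M(\zeta)=\langle x\rangle^{-2}\partial_x(L-\zeta^2)^{-1}\langle x\rangle^{-2}$$
is bounded and Lipschitz on $\operatorname{Im}\zeta\ge0$, in Hilbert–Schmidt norm.

Let $\tilde v(\omega)=\int e^{i\omega t}v\,dt$ and $\tilde G=\langle x\rangle^2\tilde F$. For $\operatorname{Im}\omega>0$ we have
$$\langle x\rangle^{-2}\tilde v_x=\mathcal M(\zeta(\omega))\tilde G,\qquad\zeta(\omega)=\sqrt{\omega-1}\sqrt{\omega+1}.$$
This extends to real $\omega$ by Plancherel's theorem and dominated convergence. It remains to show that multiplication by $\mathcal M(\zeta(\omega))$ is bounded on $H^\beta(\mathbb R_\omega;L^2)$.

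Let $d$ be the distance from $\omega'$ to $\{\pm1\}$, and let $l=|\omega-\omega'|$. Then $|\zeta(\omega)-\zeta(\omega')|\lesssim l+l(l+d)^{-1/2}$, so
$$\int\frac{\|\mathcal M(\zeta(\omega))-\mathcal M(\zeta(\omega'))\|^2}{|\omega-\omega'|^{1+2\beta}}\,d\omega\lesssim1+d^{1-2\beta}.$$
The right side is locally integrable in $\omega'$, because $\beta<1$. Also $H^\beta\subset L^\infty$, because $\beta>\frac12$. Hence
$$\int(1+d^{1-2\beta})\|\tilde G(\omega')\|^2d\omega'\lesssim\|\tilde G\|_{H^\beta}^2.$$
The characterization of $H^\beta$ by difference quotients concludes the proof. ∎

*Proof of Lemma 4.1.* Let $\chi\in C_c^\infty(-2,2)$ be equal to $1$ on $[-1,1]$. By (4.1), the part $(1-\chi(\xi/R))\hat f$ contributes $O(\varepsilon_1t^{-1})$ to both sides.

Let $G=\chi(\xi/R)\,m\hat f$, so that $\|G\|_{H^1}\lesssim\varepsilon_1t^\sigma$. We study $\int e^{it\phi}G\,d\xi$, with $\phi=\langle\xi\rangle+\xi x/t$. On $|\xi|\le8R$ we have $R^{-3}\lesssim\phi''\le1$.

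If $\phi$ has no critical point in $[-4R,4R]$, then $|\phi'|\gtrsim R^{-2}$ on the support of $G$. One integration by parts gives $O(\varepsilon_1t^{-1+\sigma})$.

Otherwise the critical point is $\xi_0$, with $t\phi(\xi_0)=\tau$ and $\phi''(\xi_0)=\langle\xi_0\rangle^{-3}$. Write
$$G=G(\xi_0)\chi(\xi/4R)+G_1.$$
Stationary phase for the first term gives the stated main term, with an error $O(\varepsilon_1t^{-3/2+\sigma})$.

For the second term, $|G_1|\le|\xi-\xi_0|^{1/2}\|G_1'\|_{L^2}$ and $|\phi'|\gtrsim R^{-3}|\xi-\xi_0|$. We estimate directly on $|\xi-\xi_0|\le t^{-1/2}$, and integrate by parts once on the complement. Both contributions are $O(\varepsilon_1t^{-3/4+\sigma})$. ∎
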